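\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb CP}
\newcommand{\RP}{\mathbb RP}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}

\begin{document}

\title{The Lagrangian rational homology spheres in $\CP^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chiang found a Lagrangian embedding of $\RP^3/D_3$ in $\CP^3$. We prove that this manifold and $\RP^3$ are the only rational homology spheres that admit a Lagrangian embedding in $\CP^3$. This answers, up to diffeomorphism, a question of Mikhalkin and Evans. The new tools are a Riemann--Roch formula and a congruence modulo $3$. Both apply to local systems whose Floer cohomology vanishes.
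\end{abstract}
\maketitle

\section{Introduction}

Chiang \cite{Ch} proved that
\[
L_\Delta=\RP^3/D_3=SU(2)/(\Z/3\rtimes\Z/4)
\]
embeds in $\CP^3$ as a Lagrangian submanifold. Like $\RP^3$, it is a rational homology sphere. Mikhalkin \cite[Question 6.22]{Mi} and Evans \cite[Problem J.5]{Ev} asked whether there are any others. We strengthen Chiang's existence theorem to a classification.

\begin{theorem}\label{main}
A closed connected $3$-manifold with finite first homology admits a Lagrangian embedding in $\CP^3$ if and only if it is diffeomorphic to $\RP^3$ or to $L_\Delta$.
\end{theorem}

The new assertion is ``only if''. No symmetry of the embedding is assumed. We do not address uniqueness of the two embeddings up to Hamiltonian isotopy.

\subsection*{Previous results}
Let $L\subset\CP^3$ be a Lagrangian rational homology sphere. Seidel \cite{Se1} proved that $H^1(L;\Z/8)\neq0$. Seidel and Biran \cite{Se1,Bi} determined the mod $2$ cohomology groups of $L$ when $2H_1(L)=0$. Konstantinov and Smith \cite{KS} proved that $L\cong\RP^3$ if its minimal Maslov number is $4$.

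The strongest earlier result that we know is in Konstantinov's thesis \cite{K2}; see also \cite[\S J.5]{Ev}. It says that in all other cases $L$ is a spherical space form with fundamental group
\begin{equation}\label{list}
\Z/4l\qquad\text{or}\qquad \Z/m\rtimes\Z/4l\quad(m\ge3,\ \gcd(m,2l)=1).
\end{equation}
Here $l\geq1$, and a generator of $\Z/4l$ acts on $\Z/m$ by inversion. This leaves infinitely many lens spaces and infinitely many prism manifolds. Theorem \ref{main} excludes all of them except Chiang's, which has $(m,l)=(3,1)$.

\subsection*{Method}
We use the Floer complex over a polynomial ring $k[t]$. When the usual Floer cohomology vanishes, this complex has finite-dimensional cohomology, and hence an Euler characteristic. Theorem \ref{RR} computes it, and shows that the resulting pairing of local systems has rank at most two. This settles the prism manifolds. Together with an argument in characteristic $2$, it also forces a lens space of order $4l$ to have Maslov $2$ disc count $\pm1$. That case is excluded with the help of a congruence modulo $3$, Theorem \ref{three}.

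The proof of Theorem \ref{RR} adds a divisor constraint to the moduli spaces of the Cardy relation \cite{Ab}. The proof of Theorem \ref{three} combines a $\Z/3$-equivariant open--closed map, as in Chen \cite{Che}, with the moving-point argument of Seidel and Wilkins \cite{SW}. Section \ref{finite} reproves the finiteness of $\pi_1(L)$ for completeness, using ideas of Damian \cite{Da} and Konstantinov \cite{K2}.

\section{Set-up}\label{setup}

Let $X=\CP^3$, with hyperplane class $H$ and $[\omega]=c_1=4H$. Let $L\subset X$ be a closed connected Lagrangian with $H_1(L)$ finite, and put $\pi=\pi_1(L)$. Since $L$ has Euler characteristic zero and $b_1=0$, it is orientable. Fix an orientation and a spin structure.

\subsection{Discs and branes}
Choose a generic smooth section of $\Lambda^3_\C TX$ that restricts on $L$ to a positive volume element. Its zero set $D\subset X\setminus L$ is dual to half the Maslov class $\mu$. Since $H^1(L;\R)=0$, every surface $u$ with boundary on $L$ satisfies
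\begin{equation}\label{mono}
\int u^*\omega=u\cdot D=\mu(u)/2 .
\end{equation}
In particular $L$ is monotone. Filling a loop by a disc $u$ and reducing $u\cdot D$ modulo $4$ defines a homomorphism $\deg\colon\pi\to\Z/4$.

Fix a generic compatible almost complex structure $J$. The unparametrised $J$-holomorphic discs of Maslov index $2$ form a closed oriented surface $M_0$. Adding a boundary marked point gives a circle bundle $M_1\to M_0$ and an evaluation map $\mathrm{ev}\colon M_1\to L$. For a generic base point $*$, set
\[
W=\sum_{u\in \mathrm{ev}^{-1}(*)}\operatorname{sign}(u)\,[\partial u]\in\Z[\pi].
\]
Moving $*$ around loops shows that $W$ is central. Every group element occurring in $W$ has $\deg=1$.

A \emph{brane of value $w$} over a field $k$ is a finite-rank local system of $k$-vector spaces on $L$ on which $W$ acts as the scalar $w$.

\subsection{Floer theory over $k[t]$}
We use monotone Floer theory with Hamiltonian perturbations, together with its standard transversality, gluing and orientation results \cite{Se2,Sh,RS}. For local systems of higher rank see \cite{Da,K1}. Signs written $\pm$ in Floer-theoretic identities depend only on orientation conventions, and not on the field or the local systems.

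Choose a Morse function $f$ on $L$ with one minimum and one maximum. If $L$ is a lens space, take $f$ with four critical points. Extend $f$ to $X$ so that it is constant on the fibres of a Weinstein neighbourhood $U$ of $L$ disjoint from $D$. Choose a perfect Morse function $F$ on $X$ with no critical points on $D$.

For small $\delta>0$, use the Hamiltonian $\delta f$ on strips and $\delta F$ on cylinders. All chords and orbits are then constant, and we use conventions in which they are graded by Morse index.

Only finitely many compactified families of domains will occur. On them choose consistent generic perturbation data as follows. The Hamiltonian term has size $O(\delta)$, with curvature supported in a region of bounded area. The almost complex structure is $J+O(\delta)$, and equals $J$ at boundary points of the domain.

\begin{lemma}\label{small}
For sufficiently small $\delta$, every solution $u$ has $u\cdot D\ge0$.

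Suppose moreover that the domain is an annulus or a half-infinite cylinder, possibly with boundary punctures. If $u$ meets $D$ and $u\cdot D=0$, then each boundary circle of $u$ is null-homotopic in $L$.
\end{lemma}

\begin{proof}
By \eqref{mono}, the energy of $u$ is $u\cdot D+O(\delta)$. This gives the first statement.

Give the domains metrics of uniformly bounded geometry, with strips of width $1$ and cylinders of circumference $1$. If $u\cdot D=0$, the mean value inequality shows that $\sup|du|\to0$ uniformly as $\delta\to0$. Points within a fixed distance of the boundary therefore map into $U$.

Since $u$ meets $D$, the domain must contain a long cylinder. Each boundary circle is then homotopic in $U$ to the image of a circle of that cylinder. This image is short, so it is contractible in $U\simeq L$.
\end{proof}

Weight each solution by its boundary holonomy and by $t^{u\cdot D}$, where $|t|=2$. By \eqref{mono} and Lemma \ref{small}, all operations are homogeneous and defined over $k[t]$. Setting $t=1$ gives the usual theory. Setting $t=0$ keeps only the small-energy solutions and gives Morse theory. We use the following standard facts \cite{Oh,PSS,Al,BC,Sh}.

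\begin{enumerate}
\item[(F1)] Branes $E_0,E_1$ of the same value give a complex
\[
C(E_0,E_1)=\bigoplus_{x\in\operatorname{Crit}(f|_L)}\Hom(E_0,E_1)_x\otimes k[t].
\]
Its reduction modulo $t$ computes $H^*(L;\Hom(E_0,E_1))$, and the Floer product reduces to the cup product. The unit $e\in C^0(E,E)$ is the identity at the minimum. Multiplication by $e$ is homotopic to the identity over $k[t]$. The same construction works over commutative coefficient rings, and for local systems of infinite rank.

\item[(F2)] The Floer complex of $\delta F$ has generators in degrees $0,2,4,6$, so its differential is zero. The PSS isomorphism identifies these generators, up to sign, with $1,H,H^2,H^3$ in
\[
Q=k[t,H]/(H^4-t^4).
\]
Counting Floer cylinders with a marked point on $D$ gives multiplication by $4H$. The Poincar\'e pairing is $\langle H^i,H^j\rangle=\delta_{i+j,3}$ for $0\le i,j\le3$.

\item[(F3)] Modulo $t$, the open--closed map is the fibrewise trace followed by the pushforward $H^*(L)\to H^{*+3}(X)$. For the trivial brane, a disc with three inputs gives $\pm\int_La\cup b\cup c$ modulo $t$.

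\item[(F4)] The closed--open map is a unital ring homomorphism sending $4H$ to $wt[e]$ (Auroux--Kontsevich--Seidel; see \cite[Lemma 2.7]{Sh}). Hence $(w^4-256)t^4e$ is exact.
\end{enumerate}

\subsection{A moving point on the divisor}\label{moving}
We will add a point $z$, moving along an arc or in a two-dimensional region of the domain, and require $u(z)\in D$. The perturbation data never depend on $z$. All constraints are made transverse by generic choices, including a small perturbation of $D$. An arc constraint lowers the dimension by one. A region constraint leaves it unchanged.

Consider bubbling in such a moduli space of dimension at most one. Deleting disc bubbles of total Maslov index $\mu\ge2$ lowers the expected dimension by $\mu$. If $z$ lies on a bubble, forgetting $z$ raises the dimension by one for an arc, and by zero for a region. What remains is regular, so its dimension must be nonnegative.

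Disc bubbling therefore occurs in only one way: $z$ tends to an endpoint of its arc on the boundary of the domain, and lies on a single Maslov $2$ disc that bubbles off there. Such a disc has intersection number $1$ with $D$, so summing over the bubbles inserts $tW$. Thus:
\begin{quote}
\emph{An endpoint of the arc on a brane of value $w$ contributes $wt$ times the operation without $z$, with the boundary orientation of that endpoint.}
\end{quote}

Deleting a sphere bubble lowers the index by at least $8$. This excludes sphere bubbles everywhere except in one term in Section \ref{mod3}, which we describe there.

\subsection{Null branes and the Euler form}
Call a brane $E$ \emph{null} if $e=dy$ for some $y\in C(E,E)[t^{-1}]$. By (F4), this holds whenever $w^4\ne256$. For each null brane fix such a $y$ of degree $-1$. It has the form
\[
y=t^{-1}y^{(1)}+t^{-2}y^{(3)},
\]
where $y^{(i)}$ is supported at critical points of index $i$. There is only one maximum, so we may define
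\[
s(E)=\tr y^{(3)}\in k .
\]

Let $E_0,E_1$ be null branes of the same value, and put $C=C(E_0,E_1)$. Then $C[t^{-1}]$ is acyclic, so we can define the integer
\[
\chi(E_0,E_1)=\sum_i(-1)^i\dim_kH^i(C).
\]
By graded Smith normal form, $C$ is a direct sum of complexes with two generators $a,b$ and
\begin{equation}\label{elem}
da=t^mb,\qquad |a|+1=|b|+2m,\qquad m\geq0 .
\end{equation}
Such a summand contributes $(-1)^{|b|}m$ to $\chi$. The generators of the summands with $m>0$ form a basis of $H^*(C/tC)$.

\begin{lemma}\label{values}
Let $h^i=\dim H^i(L;\Hom(E_0,E_1))$. If $(h^0,h^1,h^2,h^3)$ is $(0,0,0,0)$, $(1,0,0,1)$ or $(1,1,1,1)$, then respectively $\chi=0$, $\chi=2$ or $\chi\in\{1,2\}$.
\end{lemma}

\begin{proof}
The first case is clear. In the second, the degrees in \eqref{elem} must be paired as $3\to0$, with $m=2$. In the third they are paired either as $1\to0$ and $3\to2$, giving $1+1$, or as $3\to0$ and $2\to1$, giving $2-1$.
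\end{proof}

Let $\vartheta=t\,\partial_t$ act on coefficients, and put $d'=\vartheta d-d\vartheta$. The operator $d'$ counts each Floer strip $u$ with the extra weight $u\cdot D$. It is divisible by $t$ and anticommutes with $d$.

\begin{lemma}\label{trace}
Let $\lambda$ be a $k[t^{\pm1}]$-linear operator of degree $-1$ on $C[t^{-1}]$. Suppose that $d\lambda+\lambda d$ is defined over $k[t]$ and is homotopic to the identity over $k[t]$. Then the supertrace $\str(d'\lambda)$ equals $\chi(E_0,E_1)$ in $k$.
\end{lemma}

\begin{proof}
A degree zero operator on $C$ that is divisible by $t$ has zero diagonal, and hence zero supertrace. So subtracting the homotopy from $\lambda$ does not change $\str(d'\lambda)$, and we may assume $d\lambda+\lambda d=1$.

Two such contractions differ by a closed operator $\nu$. Then $d'\nu$ is closed. Since $C[t^{-1}]$ is contractible, $d'\nu$ is a supercommutator with $d$ and has zero supertrace. Hence the choice of contraction does not matter.

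A change of homogeneous basis of $C$ changes $\vartheta$ by a $k[t]$-linear operator $A$ of degree zero that is divisible by $t$. This changes $\str(d'\lambda)$ by $\str((Ad-dA)\lambda)=\str A=0$.

We may therefore compute on the summands \eqref{elem}, with $\lambda b=t^{-m}a$ and $\lambda a=0$. There $d'\lambda b=mb$, as required.
\end{proof}

\section{A Riemann--Roch formula}

\begin{theorem}\label{RR}
There are $\kappa\in\frac14\Z$ and $\varepsilon\in\{\pm1\}$, depending only on $L$ and the geometric choices above, with the following property. Let $k$ be a field of characteristic different from $2$. Let $E_0,E_1$ be null branes over $k$ of ranks $r_0,r_1$ and of the same value $w$. Then
\begin{equation}\label{eqRR}
\chi(E_0,E_1)=\kappa\, r_0r_1+\varepsilon\,\frac{256-w^4}{64}\,s(E_0)s(E_1)\qquad\text{in }k .
\end{equation}
\end{theorem}

\begin{proof}
Write $e_i=dy_i$ for the unit of $E_i$, and $S^1=\R/\Z$.

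\emph{Step 1: half-cylinders.}
Consider $[0,\infty)\times S^1$ with boundary labelled $E_0$ and an input puncture at $(0,0)$. Consider also $(-\infty,0]\times S^1$ with boundary labelled $E_1$ and an input puncture at $(0,\frac12)$. Identify $Q$ with its dual by the Poincar\'e pairing. The two domains then define open--closed maps
\[
O_i\colon C(E_i,E_i)\to Q
\]
of degree $3$. Requiring in addition that $u(z)\in D$, for a point $z$ on the ray with $S^1$-coordinate $\frac14$, defines maps $\Xi_i$ of degree $4$.

The one-dimensional moduli spaces for $\Xi_i$ have three kinds of ends. A strip may break off at the input. The point $z$ may reach the boundary. Finally, $z$ may escape along the cylindrical end onto a Floer cylinder. There are no rigid unconstrained Floer cylinders, by parity. So (F2) and \S\ref{moving} give
\begin{equation}\label{Xi}
\Xi_i(e_i)=\Xi_i(dy_i)=\pm(4H-wt)\,O_i(y_i).
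\end{equation}

Since $O_i(y_i)$ has degree $2$, we can write
\[
O_0(y_0)=\sum_{j=0}^3I_j\,t^{1-j}H^j,\qquad O_1(y_1)=\sum_{j=0}^3I'_j\,t^{1-j}H^j .
\]
By (F3), $I_3=\pm s(E_0)$ and $I_3'=\pm s(E_1)$. Put $h=w/4$. Then
\begin{multline*}
(H-ht)O_0(y_0)=(I_3-hI_0)t^2+(I_0-hI_1)tH\\
+(I_1-hI_2)H^2+(I_2-hI_3)t^{-1}H^3,
\end{multline*}
and similarly for $O_1(y_1)$.

The element $\Xi_i(e_i)$ involves no negative powers of $t$. Its coefficient of $H^2$ counts solutions with $u\cdot D=0$. By Lemma \ref{small}, each of these has trivial holonomy, and so has weight $\pm r_i$. Hence \eqref{Xi} gives
\begin{equation}\label{I}
I_2=hI_3,\quad I_1=h^2I_3+\tau_0r_0,\qquad I'_2=hI'_3,\quad I'_1=h^2I'_3+\tau_1r_1,
\end{equation}
where $\tau_0,\tau_1\in\frac14\Z$ are independent of $k$ and of the branes. Using \eqref{I}, we find
\begin{align}
\langle O_0(y_0),(H-ht)O_1(y_1)\rangle
&=I_3(I_3'-hI_0')+I_2(I_0'-hI_1')+I_1\tau_1r_1\notag\\
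&=(1-h^4)I_3I_3'+\tau_0\tau_1r_0r_1 .\label{pair}
\end{align}

\emph{Step 2: annuli.}
For $0<R<\infty$, take the annulus $[0,R]\times S^1$ with boundary circles labelled $E_0$ and $E_1$. Put input punctures at $(0,0)$ and $(R,\frac12)$. This is the family of domains used for the Cardy relation \cite{Ab,RS}. As $R\to\infty$, it breaks into the two half-cylinders of Step 1. As $R\to0$, it breaks into two three-punctured discs, joined cyclically by two long strips. These discs define the actions of $C(E_0,E_0)$ and $C(E_1,E_1)$ on $C(E_0,E_1)$. Choose perturbation data consistent with both degenerations.

Now require $u(z)\in D$ for a point $z\in[0,R]\times\{\frac14\}$. Counting rigid triples $(R,u,z)$ defines a pairing
\[
A\colon C(E_0,E_0)\otimes C(E_1,E_1)\to k[t]
\]
of degree zero. Each boundary circle is weighted by the trace of its input composed with its holonomy. The number $A(e_0,e_1)$ counts solutions with $u\cdot D=0$. By Lemma \ref{small},
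\[
A(e_0,e_1)=a\,r_0r_1
\]
for an integer $a$ independent of $k$ and of the branes.

We list the ends of the one-dimensional moduli spaces with inputs $y_0$ and $e_1$.

(i) A strip breaks off at an input. Since $dy_0=e_0$ and $de_1=0$, this contributes $\pm A(e_0,e_1)$.

(ii) The point $z$ reaches one of the boundary circles. By \S\ref{moving}, each endpoint contributes $wt$ times the count of annuli without $z$. The endpoints have opposite orientations, so these terms cancel.

(iii) $R\to\infty$, with $z$ on one of the two half-cylinders. This contributes
\[
\pm\langle O_0(y_0),\Xi_1(e_1)\rangle\pm\langle\Xi_0(y_0),O_1(e_1)\rangle .
\]
The second term vanishes because $Q$ is zero in odd degrees.

The point $z$ cannot remain in the neck. Indeed, the orbits miss $D$, so $z$ would lie on a nonconstant Floer cylinder, which has index at least $2$. But the total index, for fixed $R$ and without $z$, is $1$.

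(iv) $R\to0$. The arc carrying $z$ crosses the middle of one of the two long strips. The chords miss $D$, so in the limit $z$ lies on a nonconstant Floer strip. Since the total index is $1$, this strip has index $1$, both discs are rigid, and there are no other components.

Each intersection of this strip with $D$ determines one translate of it for which the intersection lies on the arc. Gluing then gives one end of the moduli space, with the sign of that intersection. So the strip is counted by $d'$. As in the Cardy relation, the cyclic gluing produces a supertrace. The contribution is therefore $\pm\str(d'\lambda)$, where $\lambda$ is the composite of multiplication by $y_0$ and multiplication by $e_1$.

With the usual Koszul signs, $d\lambda+\lambda d$ is the composite of the multiplications by $e_0$ and $e_1$. By (F1) and Lemma \ref{trace}, this end contributes $\pm\chi(E_0,E_1)$.

By \S\ref{moving} there are no other ends. Summing the contributions and using \eqref{Xi} and \eqref{pair}, we obtain
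\[
\chi(E_0,E_1)=(\pm a\pm4\tau_0\tau_1)\,r_0r_1\pm4(1-h^4)\,s(E_0)s(E_1).
\]
Since $4\tau_0\tau_1\in\frac14\Z$ and $4(1-h^4)=(256-w^4)/64$, this is \eqref{eqRR}.
\end{proof}

\begin{corollary}\label{rank}
\begin{enumerate}
\item[(a)] Suppose $\operatorname{char}k\ne2$. For null branes $E_1,\dots,E_n$ of the same value, the matrix $(\chi(E_i,E_j))$ has rank at most $2$ over $k$.
\item[(b)] Suppose $\pi$ is finite and $w\in\C$ satisfies $w^4\ne256$. Then at most two irreducible complex representations of $\pi$ have value $w$.
\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{eqRR}, the matrix is a sum of two matrices of rank at most one. This proves (a).

For (b), irreducible representations are branes by Schur's lemma, and those of value $w$ are null by (F4). We have $H^*(L;\Hom(E_i,E_j))=H^*(S^3)\otimes\Hom_\pi(E_i,E_j)$. By Lemma \ref{values}, the matrix in (a) is twice the identity.
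\end{proof}

\begin{remark}
Formula \eqref{eqRR} can be tested on Chiang's Lagrangian. Its two irreducible representations of rank $2$ have value $0$. Applied to them, \eqref{eqRR} gives $(2-4\kappa)^2=(4\kappa)^2$, so $\kappa=\frac14$. The trivial brane has value $\pm3$ \cite{EL1}. For it the formula reads $\frac74=\varepsilon\frac{175}{64}s^2$, so $s=\pm\frac45$. The denominator agrees with the theorem of Evans and Lekili \cite{EL1} that the Floer cohomology of $L_\Delta$ is nonzero exactly in characteristic $5$. We do not use this remark below.
\end{remark}

\section{A congruence modulo 3}\label{mod3}

\begin{theorem}\label{three}
Let $E$ be the trivial rank one brane over $k=\F_3$. If $E$ is null and has value $w=\pm1$, then $s(E)=0$.
\end{theorem}

\begin{proof}
\emph{Step 1: equivariant operations.}
Let $\Sigma$ be the closed unit disc with input punctures at the cube roots of unity. Let $g$ generate $\Z/3$, acting on $\Sigma$ by rotation and acting freely on the sphere $S^{11}$. Choose perturbation data on $\Sigma$ that are parametrised by $S^{11}$ and invariant under the diagonal action. Take the almost complex structure at $0\in\Sigma$ to be $J$. Since the action on $S^{11}$ is free, invariance does not obstruct transversality.

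Let $B$ be the simplicial chain complex over $k$ of an invariant smooth triangulation of $S^{11}$, with $i$-chains placed in degree $-i$. Put
\[
\widetilde C=C(E,E)[t^{-1}],\qquad K=B\otimes_k\widetilde C\otimes_k\widetilde C\otimes_k\widetilde C .
\]
Write $\partial$ for the differential of $K$. Since $E$ is null, $K$ is acyclic. The element $g$ acts on $B$ and cyclically permutes the other three factors, with Koszul signs. In characteristic $3$,
\[
N:=1+g+g^2=(g-1)^2 .
\]

Let $P\subset X$ be a generic closed oriented submanifold of codimension $2i$. Define three maps $K\to k[t^{\pm1}]$, each $k[t^{\pm1}]$-linear in every factor $\widetilde C$.
\begin{itemize}
\item $O_P$ counts pairs $(v,u)$, where $v$ lies in the given simplex and $u$ is a solution for the data at $v$, with the given inputs and with $u(0)\in P$.
\item $\Xi_P$ also requires $u(z)\in D$, where $z$ lies on a fixed radius $\ell$ that does not end at a puncture.
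\item $\Theta_P$ is like $\Xi_P$, but $z$ lies in the sector of angle $2\pi/3$ between $\ell$ and $g^{-1}\ell$. We number the punctures so that this sector contains the first one.
\end{itemize}
The map $O_P$ has degree $2i-3$ and satisfies $O_Pg=O_P$ and $O_P\partial=0$.

Let $P_i$ be a generic linear subspace of complex codimension $i$, for $0\le i\le3$. For $P=P_i$ we claim that
\begin{align}
\Xi_P\,\partial&=O_{D\cap P}+4\delta_{i,3}\,t^4O_X-wt\,O_P,\label{r1}\\
\Theta_P\,\partial+O_P\,d'_1&=\pm\,\Xi_P\,(g-1),\label{r2}\\
\Theta_P\,N&=O'_P .\label{r3}
\end{align}
Here $d'_1$ is $d'$ acting on the first factor $\widetilde C$. The map $O_P'$ is $O_P$ with each solution given the extra weight $u\cdot D$. The sign in \eqref{r2} does not depend on $P$, since $P$ has even codimension.

For \eqref{r1}, consider the one-dimensional moduli spaces for $\Xi_P$. Faces of the simplex and strip breaking give the left side. The outer endpoint of $\ell$ gives $-wtO_P$, by \S\ref{moving}. If $z\to0$ without bubbling, we get $O_{D\cap P}$.

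Without $z$ and the constraint $P$, the moduli space has dimension $2i+2\le8$. So a sphere can bubble only if $i=3$. The principal component is then rigid with no constraints, and it misses $D$ along $\ell$. The bubble has degree one, joins $u(0)$ to the point $P$, and carries $z$. There is algebraically one line through two points, and it meets $D$ algebraically four times. The condition $z\in\ell$ fixes the angle of the gluing parameter. These ends contribute $4t^4O_X$.

For \eqref{r2}, consider the one-dimensional moduli spaces for $\Theta_P$. They have no bubbling. Faces of the simplex, and strip breaking with $z$ on the principal component, give $\Theta_P\partial$. Breaking with $z$ on the strip can happen only at the first puncture, and gives $O_Pd_1'$. In both cases an end carries the sign of the corresponding end for $O_P$, multiplied by the intersection sign at $z$. The two sides of the sector give the right side of \eqref{r2}. The corner $z=0$ has codimension two and does not contribute.

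Finally, the three translates of the sector tile $\Sigma$. Together they count all intersections of a rigid solution with $D$, which proves \eqref{r3}.

Let $\vartheta_j$ be $\vartheta$ acting on the $j$th factor $\widetilde C$, and put $\widetilde\Theta_P=\Theta_P+O_P\vartheta_1$. We have $\vartheta_1\partial-\partial\vartheta_1=d'_1$ and $\vartheta O_P=O_P'+O_P(\vartheta_1+\vartheta_2+\vartheta_3)$. So \eqref{r2} and \eqref{r3} become
\begin{equation}\label{r4}
\widetilde\Theta_P\,\partial=\pm\,\Xi_P\,(g-1),\qquad \widetilde\Theta_P\,N=\vartheta\, O_P .
\end{equation}

\emph{Step 2: secondary classes.}
Starting from a vertex $\Delta_0$, choose $n$-chains $\Delta_n\in B$, for $n\le10$, with
\[
\partial\Delta_{2j-1}=(g-1)\Delta_{2j-2},\qquad\partial\Delta_{2j}=N\Delta_{2j-1}.
\]
Put $c_n=\Delta_n\otimes e\otimes e\otimes e$ and $Y_0=\Delta_0\otimes y\otimes e\otimes e$. Set $Y_n=0$ for $n<0$. Since $K$ is acyclic and $N(g-1)=0$, we can inductively choose $Y_n\in K$ of degree $-n-1$ with
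\[
\partial Y_{2j-1}=c_{2j-1}-(g-1)Y_{2j-2},\qquad \partial Y_{2j}=c_{2j}-NY_{2j-1}.
\]
Write $\equiv$ for equality in $k[t^{\pm1}]/k[t]$. By Lemma \ref{small}, each of our operations sends $c_n$ and its translates into $k[t]$. For $j\le5$ define
\[
Z_j(P)=O_P(Y_{2j})\in k[t^{\pm1}]/k[t].
\]

For $i\le2$, the cycles $D\cap P_i$ and $4P_{i+1}$ are homologous. Constrain $u(0)$ to a generic chain between them. This gives a $g$-invariant operation $G$ with $O_{D\cap P_i}-4O_{P_{i+1}}=G\partial$. Since $GN=3G=0$, we have $G\partial Y_{2j}\equiv0$. Hence $Z_j(D\cap P_i)=4Z_j(P_{i+1})$.

Write $Z_j^i=Z_j(P_i)$ for $i\le3$, and $Z_j^4=t^4Z_j^0$. For $P=P_i$, equations \eqref{r1} and \eqref{r4} give
\begin{align*}
4Z_j^{i+1}-wtZ_j^i&\equiv\Xi_P\partial Y_{2j}\equiv-\Xi_P(g-1)^2Y_{2j-1}\\
&=\mp\widetilde\Theta_P(g-1)\partial Y_{2j-1}
\equiv\pm\widetilde\Theta_P(g-1)^2Y_{2j-2}\equiv\pm\vartheta Z^i_{j-1}.
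\end{align*}
The substitution $t\mapsto wt$ preserves $t^4$ and $\vartheta$, so we may assume $w=1$. Multiplying $Z^i_j$ by $(-1)^j$ if necessary, we may assume the last sign is negative. Since $4=1$ in $k$, we obtain
\begin{equation}\label{rec}
Z_j^{i+1}=tZ_j^i-\vartheta Z^i_{j-1}\qquad(0\le i\le3,\ 0\le j\le5).
\end{equation}

\emph{Step 3: the recurrence.}
By homogeneity, $Z_j^i$ is a multiple of $t^{i-j-2}$. For $1\le m\le7-i$, let $b^i_m$ be the coefficient of $t^{-m}$ in $Z^i_{m+i-2}$. Put $b_m=b_m^0$. Then $b_1=0$, because $Z_{-1}^0=0$. By (F3) and the choice of $Y_0$, we have $b_2=\pm s(E)$.

Equation \eqref{rec} and the definition of $Z_j^4$ say that
\[
b^{i+1}_m=m\,b^i_m+b^i_{m+1},\qquad b^4_m=b_{m+4}.
\]
Expanding $b^4_m$ for $m=1,2,3$ gives
\begin{align*}
b_1+15b_2+25b_3+10b_4&=0,\\
16b_2+65b_3+55b_4+14b_5&=0,\\
81b_3+175b_4+97b_5+18b_6&=0 .
\end{align*}
The sum of these equations is
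\[
b_1+31b_2+171b_3+240b_4+111b_5+18b_6=0 .
\]
In $\F_3$ this reads $b_1+b_2=0$. Hence $s(E)=0$.
\end{proof}

\section{Lens spaces in characteristic 2}

In this section $k=\overline{\F}_2$. Let $\mathcal F$ be the split-closed derived monotone Fukaya category of $\CP^3$ over $k$ at the value $0$. It is $\Z/2$-graded. We use three known results.
\begin{itemize}
\item Over an algebraically closed field of any characteristic, each summand of the Fukaya category of a toric Fano manifold is split-generated by the monotone torus fibre with a suitable rank one local system \cite[Corollary 1.3.1]{EL2}. Here the quantum cohomology $k[H]/(H-1)^4$ is local, so there is one summand. The potential $x+y+z+1/xyz$ has only the critical point $(1,1,1)$. So the Clifford torus $T$, with trivial local system, split-generates $\mathcal F$.
\item $HF^*(T,T)$ is an $8$-dimensional Clifford algebra. It has odd generators $v_1,v_2,v_3$ with $v_i^2\in k$ and $v_iv_j+v_jv_i=1$ for $i\ne j$ \cite{Cho,Sm}.
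\item $HF^*(\RP^3,\RP^3)=k[x]/(x^4-1)$, with $x$ odd \cite{BC,Ha}.
\end{itemize}

\begin{lemma}\label{four}
If an object of $\mathcal F$ has a $4$-dimensional graded endomorphism algebra, then that algebra is isomorphic to $k[x]/(x^4-1)$ with $x$ odd.
\end{lemma}

\begin{proof}
The elements $v_1,v_2$ generate the graded matrix algebra $\End(k^{1|1})$, and $\theta=v_1+v_2+v_3$ commutes with them. Hence $T\cong S\oplus S[1]$, where $S$ split-generates $\mathcal F$ and has endomorphism algebra $k\oplus k\theta$.

By parity, a strictly unital minimal model for the endomorphisms of $S$ is given by $\mu^j(\theta,\dots,\theta)=q_j\cdot1$ for $j\ge2$. Put $q(z)=\sum q_jz^j$, and let $m\in\{2,3,\dots,\infty\}$ be its order of vanishing.

Let $\mathcal M$ be the category of finite-rank matrix factorisations of $q$ over $k[[z]]$. If $q=0$, keep only those with finite-dimensional cohomology. By Smith normal form, each object is a direct sum of objects $\mathsf M_a=(z^a,q/z^a)$, with $0<a<m$, and their shifts. If $m$ is finite, then $\mathsf M_a[1]\cong \mathsf M_{m-a}$. Direct computation gives
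\[
\dim\Hom^*(\mathsf M_a,\mathsf M_b)=2\min(a,b,m-a,m-b).
\]
The even endomorphism ring of $\mathsf M_a$ is a quotient of $k[[z]]$, and so is local. Thus $\mathcal M$ is split-closed.

Introduce a formal variable $\xi$ and expand
\[
\begin{pmatrix}0&\dfrac{q(z)-q(\xi)}{z-\xi}\\[2mm] z-\xi&0\end{pmatrix}=\sum_{j\ge0}\xi^j\phi_j .
\]
Here $\phi_0$ is the differential of $\mathsf M_1$, and $\phi_1$ represents its nonzero odd endomorphism. The square of the matrix is $q(z)-q(\xi)$. This identity says precisely that the assignments $\theta^{\otimes j}\mapsto\phi_j$ define a strictly unital $A_\infty$ morphism from the minimal model of $S$ to the endomorphisms of $\mathsf M_1$. It is a quasi-isomorphism. Since $S$ split-generates, $\mathcal F$ embeds fully faithfully in $\mathcal M$.

By the dimension formula, an object of $\mathcal M$ with two or more indecomposable summands has an endomorphism algebra of dimension at least $8$. So an object with a $4$-dimensional endomorphism algebra is $\mathsf M_2$ or $\mathsf M_2[1]$. All such objects therefore have isomorphic graded endomorphism algebras, and $\RP^3$ is one of them.
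\end{proof}

Now let $L$ be a lens space, and let $\psi\colon\pi\to\C^\times$ be a character. Write $\Z[\psi]$ for the ring generated by its values. The complex $C(\psi,\psi)$ is defined over $\Z[\psi][t]$. It has a basis $e,x_1,x_2,x_3$, with $|x_i|=i$, such that
\begin{equation}\label{lens}
de=0,\quad dx_1=|\pi|\,x_2+\alpha te,\quad dx_2=0,\quad dx_3=\beta tx_2+\nu t^2e
\end{equation}
for some $\alpha,\beta,\nu\in\Z[\psi]$. Indeed, (F1) and the grading give these formulas, except that $dx_2$ might be a multiple of $tx_1$. That multiple is zero because $d^2x_1=0$.

\begin{proposition}\label{two}
Suppose that $L$ is a lens space and that $\deg\colon\pi\to\Z/4$ is onto. Then $\psi(W)$ lies in no prime ideal of $\Z[\psi]$ above $2$.
\end{proposition}

\begin{proof}
Otherwise $\psi$ reduces to a rank one brane $E$ of value $0$ over $k$. We first show that the differential of $C(E,E)$ vanishes.

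Over $k[\eta]/(\eta^2)$, let $E_\eta$ be the twist of $E$ by the character $\gamma\mapsto(1+\eta)^{\deg\gamma}$. Its value is $(1+\eta)\cdot0=0$. In $C(E,E_\eta)$ we have $de=\eta x_1$ up to a unit, by (F1). So $\eta\,dx_1=0$, which means that $dx_1=0$ in $C(E,E)$.

We also have $dx_2=0$, by \eqref{lens}. By Poincar\'e duality, the cocycle $x_1x_2$ is a nonzero multiple of $x_3$ plus a multiple of $tx_1$. Hence $dx_3=0$.

Set $t=1$. The algebra $HF^*(E,E)$ is $4$-dimensional, and $x_1$ generates its odd part as a module over its even part. The generator of $H^1(L;\F_2)$ lifts to $\deg\in H^1(L;\Z/4)$, so its cup square is zero. By (F1) and the grading, $x_1^2$ is therefore a scalar.

In $k[x]/(x^4-1)$, however, a generator of the odd part has the form $ax+bx^3$ with $a\ne b$. Its square is $(a+b)^2x^2$, which is not a scalar. This contradicts Lemma \ref{four}.
\end{proof}

\section{The fundamental group is finite}\label{finite}

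The result of this section is due to Konstantinov \cite{K2}. We use geometrisation and standard facts on $3$-manifold groups, for which see \cite{AFW,Sc}.

\begin{proposition}\label{fin}
The group $\pi$ is finite.
\end{proposition}

\begin{proof}
Suppose that $\pi$ is infinite. We first show:
\begin{equation}\label{nonzero}
W\ne0\text{ in }k[\pi]\quad\text{for every field $k$ with $\operatorname{char}k\neq2$.}
\end{equation}
Otherwise the trivial brane $k$ is null, so the complex $C(k,k[\pi])[t^{-1}]$ is defined and acyclic. But $H^*(L;k[\pi])=H_{3-*}(\widetilde L;k)$ is nonzero, and it lies in odd degrees because the universal cover $\widetilde L$ is noncompact and simply connected. So the spectral sequence of the filtration by powers of $t$ degenerates. This filtration is finite in each degree, so the complex is not acyclic. This proves \eqref{nonzero}.

Since $W$ is central and nonzero, $\pi$ has an element with $\deg=1$ and finite conjugacy class. In particular $\pi\not\cong\Z/2*\Z/2$. No other nontrivial free product has a nontrivial finite conjugacy class. Hence $L$ is prime, and therefore aspherical. A finite-index subgroup of $\pi$ has a central element of infinite order, so $L$ is Seifert fibred.

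If $L$ is flat, it is the Hantzsche--Wendt manifold, the only flat rational homology $3$-sphere. The elements of its fundamental group with finite conjugacy class are the translations. These are products of squares, so $\deg$ is even on them. This is a contradiction.

In the remaining geometries, the elements with finite conjugacy class are the powers of the regular fibre $\gamma$. So $W=\sum a_j\gamma^j$, and $\deg\gamma$ is odd. Then $\gamma$ is not conjugate to $\gamma^{-1}$, so the base orbifold is orientable. As $H_1(L)$ is finite and $\pi$ is infinite, the base is a sphere with at least three cone points, of orders $m_i\ge2$. Each $m_i$ is odd, because $\gamma$ is an $m_i$th power. Let $p$ be a prime dividing $m_1$, and put $\Gamma=\pi/\langle\gamma\rangle$.

By Mayer--Vietoris, restriction $H^2(\Gamma;\F_p)\to\bigoplus_iH^2(\Z/m_i;\F_p)$ is injective; this uses $p\mid m_1$. Since $\pi$ is torsion-free, the Euler class of the central extension $\pi\to\Gamma$ restricts to a generator of each $H^2(\Z/m_i;\Z)$. Multiplication by the Euler class is therefore injective on $H^2(\Gamma;\F_p)$. By the Gysin sequence, $H^3(\Gamma;\F_p)\to H^3(L;\F_p)$ is onto.

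The composite $M_1\to L\to B\Gamma$ kills the circle fibres. So it factors, up to homotopy, through the surface $M_0$. It follows that $\mathrm{ev}^*$ vanishes on $H^3(L;\F_p)$, so every component of $M_1$ maps to $L$ with degree divisible by $p$. Each $a_j$ is a sum of such degrees. Hence $W=0$ in $\F_p[\pi]$, contradicting \eqref{nonzero}.
\end{proof}

\section{Proof of Theorem \ref{main}}

The manifold $\RP^3$ embeds as the real locus, and $L_\Delta$ embeds by \cite{Ch}. Conversely, let $L$ be as in Section \ref{setup}. By Proposition \ref{fin} and geometrisation, $L$ is a spherical space form.

Suppose first that $W=0$. Then every irreducible complex representation of $\pi$ has value $0$. By Corollary \ref{rank}(b), $\pi$ has at most two conjugacy classes, so $|\pi|\le2$. Seidel's theorem $H^1(L;\Z/8)\ne0$ excludes $S^3$. Hence $L\cong\RP^3$.

Now suppose that $W\ne0$, so that $\deg\colon\pi\to\Z/4$ is onto. In the classification of spherical $3$-manifold groups \cite{AFW}, those with a quotient $\Z/4$ are exactly the groups \eqref{list}.

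\subsection*{Prism manifolds}
Let $\pi=\Z/m\rtimes\Z/4l$. The elements on which $\deg$ is even form the index two subgroup $\Z/m\times\Z/2l$. This subgroup has $2l(m-1)$ characters that are nontrivial on $\Z/m$. They induce $l(m-1)$ distinct irreducible representations of $\pi$.

The characters of these representations vanish on elements with $\deg=1$, so they all have value $0$. Corollary \ref{rank}(b) gives $l(m-1)\le2$. Hence $(m,l)=(3,1)$. A spherical $3$-manifold with noncyclic fundamental group is determined by that group, so $L\cong L_\Delta$.

\subsection*{Lens spaces}
Let $\pi=\Z/4l$. We derive a contradiction in three steps. For a complex character $\psi$ of $\pi$, write $w_\psi=\psi(W)$.

\emph{Step 1: every $w_\psi$ is a unit of $\Z[\psi]$.}
Otherwise $\psi$ reduces to a rank one brane $E$ of value $0$ over some field $\overline{\F}_p$. By Proposition \ref{two}, $p$ is odd. Twist $E$ by the characters $\gamma\mapsto\zeta^{\deg\gamma}$, where $\zeta^4=1$. This gives four distinct branes of value $0$, all null by (F4).

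A nontrivial rank one local system on a lens space has zero cohomology. The trivial one has Betti numbers $(1,0,0,1)$ or $(1,1,1,1)$. By Lemma \ref{values}, the Euler matrix of the four branes is diagonal, with diagonal entries in $\{1,2\}$. It has rank $4$ over $\overline{\F}_p$, contradicting Corollary \ref{rank}(a). This proves Step 1.

In particular, the trivial character has value $w=\pm1$. In its complex \eqref{lens}, put
\[
x=x_3-\frac{\beta}{|\pi|}\,tx_1,\qquad n=\nu-\frac{\alpha\beta}{|\pi|}\in\Z[1/|\pi|].
\]
Then $dx=nt^2e$. The trivial brane is null over $\Q$ by (F4), so $n\ne0$. We may take $y=x/(nt^2)$, which gives $s=1/n$. Lemma \ref{values} and Theorem \ref{RR} now give
\begin{equation}\label{key}
2-\kappa=\varepsilon\,\frac{255}{64\,n^2}.
\end{equation}

\emph{Step 2: $3$ does not divide $|\pi|$.}
Otherwise let $\psi$ be a character of order $3$, and put $\rho=e^{2\pi i/3}$. By Step 1, $w_\psi$ is a sixth root of unity. In particular $\psi$ is null over $\Q(\rho)$. Theorem \ref{RR} and \eqref{key} give
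\[
(256-w_\psi^4)\,s(\psi)^2=255/n^2 .
\]
Taking norms to $\Q$ shows that the norm of $256-w_\psi^4$ is a square.

If $w_\psi^4\ne1$, this norm is $256^2+256+1$, which lies strictly between $256^2$ and $257^2$. So $w_\psi^4=1$, and hence $w_\psi=\pm1$. Since $w_\psi\equiv w$ modulo $1-\rho$, we get $w_\psi=w$. The three characters $1,\psi,\bar\psi$ then all have value $w$. This contradicts Corollary \ref{rank}(b).

\emph{Step 3: reduction modulo $3$.}
By Step 2, $x$ and $n$ are $3$-integral. The left side of \eqref{key} lies in $\frac14\Z$, and $3$ divides $255$ exactly once. Hence $n$ is a $3$-adic unit.

The identity $e=d\bigl(x/(nt^2)\bigr)$ can therefore be reduced modulo $3$. It shows that the trivial brane over $\F_3$ is null, with value $\pm1$ and with $s=1/n\ne0$. This contradicts Theorem \ref{three}, and completes the proof. \qed

\end{document}
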